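\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{Existence and regularity of foams in Kelvin's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension the least area per unit volume in Kelvin's problem is attained by a locally finite foam. The foam minimizes area under compact perturbations, its bubbles have uniformly controlled size, and in $\R^3$ it obeys Plateau's laws. We also show that minimizing clusters with $N$ chambers of unit volume satisfy density and curvature estimates independent of $N$. Both results come from a bound on the Lagrange multipliers of the volume constraints, which, following an idea of Julin, we derive from the second variation.
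\end{abstract}

\maketitle

\section{Introduction}

Kelvin's problem \cite{Kel} is to divide $\R^n$, $n\ge2$, into chambers of unit volume using as little area as possible. If $P(u,A)$ denotes the area of the interfaces of a partition $u$ inside a set $A$, and $Q_R=(-R/2,R/2)^n$, the quantity of interest is
\begin{equation}\label{kelvin}
\kappa_n=\inf\Big\{\liminf_{R\to\infty}\frac{P(u,Q_R)}{R^n}\ :\ \text{all chambers of $u$ have volume one}\Big\}.
\end{equation}
The problem is the basic model of a dry foam. In the plane the hexagonal honeycomb is optimal by the theorem of Hales \cite{Hal}. In $\R^3$ the best known candidate is due to Weaire and Phelan \cite{WP}. Whether least-area partitions exist, in which sense, and how regular they are is among the problems collected in \cite{SM}. Morgan \cite{Mor} proved that a minimizer exists. However, the average in \eqref{kelvin} ignores changes on sets of density zero, so attaining it implies no regularity. To our knowledge it has remained open for $n\geq3$ whether the optimal value is attained by a foam, that is, by a locally finite system of constant mean curvature films which obeys Plateau's laws.

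With finitely many chambers, existence and regularity go back to Almgren \cite{Alm} and Taylor \cite{Tay}. See \cite{Cho,CN} for periodic partitions and \cite{NPST} for existence with infinitely many chambers of finite total volume. The regularity theory begins with Almgren's volume-fixing lemma, which turns a constrained minimizer into an almost minimizer. The constants in that lemma depend on the minimizer, and in particular on the number $N$ of chambers. They do not prevent the chambers from breaking into ever smaller pieces, or the curvatures from blowing up, as $N\to\infty$. Our aim is to remove this dependence. The main result is the following.

\begin{theorem}\label{thm1}
For every $n\ge2$ there are a constant $C$ and a closed set $K\subset\R^n$ with the following properties. The components $D_1,D_2,\dots$ of $\R^n\setminus K$ have volume at most one and form a partition $u$ with $P(u,\cdot)=\Ha(K\cap\cdot)$. Moreover:
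\begin{enumerate}
\item[(i)] If $v$ is a partition into chambers of volume at most one which agrees with $u$ outside a compact subset of a ball $B$, then $P(u,B)\le P(v,B)$.
\item[(ii)] Every open cube $Q$ of side $R$ satisfies $|P(u,Q)-\kappa_nR^n|\le 2nR^{n-1}$.
\item[(iii)] Each $D_i$ contains a ball of radius $1/C$, has diameter at most $C$, and touches at most $C$ other components.
\item[(iv)] Outside a closed $\Ha$-null set, $K$ is a smooth hypersurface whose mean curvature is locally constant and bounded by $C$. For $n=3$ the set $K$ obeys Plateau's laws.
\end{enumerate}
Finally, one may add to $K$ round spheres, disjoint from $K$ and from each other, of which $O(\log R)$ meet $Q_R$, and arrange the resulting components in finite groups of volume exactly one. This gives a locally finite minimizer of \eqref{kelvin} made of constant mean curvature films, which for $n=3$ obeys Plateau's laws.
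\end{theorem}

The bound $|D_i|\le1$ is the natural constraint for a single bubble. Indeed, the last statement shows that it leads to the same constant as \eqref{kelvin}, where the chambers need not be connected. The method applies also to finitely many exactly prescribed volumes. We write $T_L=\R^n/L\mathbb Z^n$.

\begin{theorem}\label{thm2}
Let $u$ be a partition of $T_L$, $L\ge2$, or a cluster in $\R^n$, which has least perimeter among those with chambers of volumes $m_1,\dots,m_N\ge1$. There is $C$, depending only on $n$, such that
\begin{equation}\label{fixing}
P(u)\le P(v)+C\sum_{i=1}^N\big||F_i|-m_i\big|
\end{equation}
for every partition, respectively every bounded cluster, $v$ with chambers $F_1,\dots,F_N$. The mean curvature of the interfaces of $u$ is bounded by $C$, and every component of a chamber contains a ball of radius $1/C$. The $i$-th chamber has perimeter at most $Cm_i$, has at most $Cm_i$ components, each of diameter at most $Cm_i$, and touches at most $Cm_i$ other chambers.
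\end{theorem}

For unit volumes all these bounds depend only on the dimension. The results on large minimizing clusters that we know of, such as \cite{HM,CDM}, are planar and rest on Hales' theorem.

\begin{remark}
We do not determine $\kappa_n$. Nor do we prove that the chambers in Theorem \ref{thm2} are connected, or that every $D_i$ in Theorem \ref{thm1} has volume exactly one. Properties (i) and (iii) are claimed for $K$, before the spheres are added.
\end{remark}

The main difficulty is to bound the Lagrange multipliers of the volume constraints. Julin \cite{Jul} met this difficulty in the minimizing movements scheme for volume preserving mean curvature flow, where volume-fixing arguments do not give the right dependence on the time step. His idea is to get the bound from the second variation, spreading the volume defect of a local variation over the whole set, and to deduce the density estimates from it. We adopt this plan. Subtracting a mean value from a test function, as in \cite{Jul}, would change the volumes of the neighboring chambers. Instead we solve a Poisson equation whose source is spread over the interior of the chambers involved. If the multipliers are at most $\Lambda$, the second variation along the resulting flow is $O(\Lambda^2)$. A multiplier of size $\Lambda$ then lets us gain area $\Lambda\eps-C\Lambda^2\eps^2$ by moving a volume $\eps$. The same volume can be handed back by a cut of area $C\eps^{(n-1)/n}$, and so $\Lambda$ cannot be large.

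The use of an upper bound for the second variation to control a first derivative is familiar from the isoperimetric profile \cite{BP}. We run the argument on a penalized problem, in the spirit of \cite{EF}. The proofs are self-contained apart from standard facts on varifolds, sets of finite perimeter and the Poisson equation, and the regularity results quoted in Proposition \ref{prop:regularity}.

\section{Preliminaries}

We work in $\R^n$ or in $T_L$ with $L\ge2$, where open balls of radius at most one are Euclidean. The letters $c,C$ denote positive constants depending only on $n$.

A \emph{partition} of an open set $U$ is a measurable map $u$ from $U$ to a countable set of labels, with \emph{chambers} $E_i=\{u=i\}$, such that the measure $\mu_u=\frac12\sum_i|D\chi_{E_i}|$ is locally finite. We write $P(u,A)=\mu_u(A)$, and $P(u)$ for the total mass. The partition is \emph{locally finite} if each compact set meets only finitely many chambers. A \emph{cluster} is a partition of $\R^n$ with labels $0,\dots,N$ in which only the exterior $E_0$ has infinite volume.

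By \cite[Theorem 4.17]{AFP}, $\Ha$-almost every point either has density one for some $E_i$, and then we set $u(x)=i$, or lies in exactly one \emph{interface} $\Sigma_{ij}=\pa^*E_i\cap\pa^*E_j$. The measure $\mu_u$ is the restriction of $\Ha$ to the union $\Sigma_u$ of the interfaces. We will use two consequences. First, merging labels erases the interfaces between them and creates no new ones. Second, if $W$ is a ball or a finite union of boxes, and $w$ equals $v$ in $W$ and $u$ outside, then up to an $\Ha$-null set
\begin{equation}\label{glue}
\Sigma_w\cap\pa W\subset\Sigma_u\cup\Sigma_v\cup\{u\ne v\}.
\end{equation}

\begin{definition}
A partition $u$ of $U$ is \emph{$\Lambda$-minimal} if
\[
P(u,U')\le P(v,U')+\Lambda|\{u\ne v\}|
\]
whenever $v$ has the same set of labels, $U'$ is open and $\{u\ne v\}\Subset U'\Subset U$. We denote the support of $\mu_u$ by $K_u$ and call the components of $U\setminus K_u$ the \emph{bubbles} of $u$.
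\end{definition}

Since $u$ is almost everywhere constant on each bubble, the following proposition allows us to regard each chamber as an open union of bubbles.

\begin{proposition}\label{prop:regularity}
Let $u$ be a locally finite $\Lambda$-minimal partition of $U$.
\begin{enumerate}
\item[(a)] The multiplicity one varifold of $\Sigma_u$ has generalized mean curvature bounded by $\Lambda$. If $B_r(x)\subset U$ and $\Lambda r\le1$, then
\begin{equation}\label{area}
\mu_u(B_r(x))\le Cr^{n-1},\qquad\text{and}\qquad \mu_u(B_r(x))\ge cr^{n-1}\ \text{ if }x\in K_u.
\end{equation}
In particular $\Ha(K_u\setminus\Sigma_u)=0$.
\item[(b)] If some of the bubbles are given new labels of their own, then $\mu_u$ does not change and the new partition is $\Lambda$-minimal.
\item[(c)] Outside a closed $\Ha$-null set, $K_u$ is a $C^{1,\alpha}$ hypersurface, and locally it separates exactly two chambers. For $n=3$ it obeys Plateau's laws: it consists of $C^{1,\alpha}$ surfaces which meet in threes at $120^\circ$ along curves, and these curves meet in fours at isolated points at the angle $\arccos(-1/3)$.
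\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi_t$ be the flow of a smooth vector field $X$ with compact support. For smooth $w$, and by strict approximation for $w\in BV$,
\[
\|w\circ\Phi_{-t}-w\|_{L^1}\le(|t|+O(t^2))\int|X|\,d|Dw|.
\]
Apply this to the functions $\chi_{E_i}$ and compare $u$ with $u\circ\Phi_{-t}$. It follows that the first variation along $X$ is at most $\Lambda\int|X|\,d\mu_u$ in absolute value. The lower bound in \eqref{area} is then a consequence of the monotonicity formula \cite[\S17]{Sim}. For the upper bound, replace $u$ by a constant in $B_s(x)$ and let $s\uparrow r$. The last claim in (a) follows from the lower bound and the density theorem for Hausdorff measures.

In (b), the interfaces of the new partition contain those of $u$ and lie in $K_u$, so the measure is unchanged by (a). Merging the new labels back turns a competitor for the new partition into a competitor for $u$. This increases neither its perimeter nor the set on which it differs from the given partition.

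Part (c) collects known local results. For the first statement see \cite{Alm} and \cite[Chapter 30]{Mag}. The second is Taylor's theorem \cite{Tay}, in the form for $\Lambda$-minimal clusters given in \cite{LM}.
\end{proof}

We will use two penalized functionals on $T_L$. The first is defined on all finite partitions, with any number of labels, by
\[
\F_\Lambda(u)=P(u)+\Lambda\sum_i(|E_i|-1)_+ .
\]
For the second, fix $m_1,\dots,m_N\ge1$ with $\sum_im_i=L^n$, and for partitions with labels $1,\dots,N$ set
\[
\G_\Lambda(u)=P(u)+\Lambda\sum_{i=1}^N\phi(m_i-|E_i|),\qquad \phi(t)=t_++(t-\tfrac14)_+ .
\]
For a fixed finite set of labels, both have minimizers by compactness in $BV$. Changing $u$ on a set of measure $s$ raises the two penalties by at most $\Lambda s$ and $2\Lambda s$. The minimizers are therefore $\Lambda$-minimal and $2\Lambda$-minimal, respectively.

\section{Density estimates}

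This section contains the two estimates on which the theorems depend. The first is a density estimate at the scale $1/\Lambda$, with a constant independent of the number of chambers.

\begin{proposition}\label{prop:density}
There is $\theta=\theta(n)\in(0,1)$ with the following property. Let $u$ be a locally finite $\Lambda$-minimal partition of $\R^n$ or $T_L$, with $\Lambda\ge1$. If $D$ is a bubble, $x\in\overline D$ and $r\le1/\Lambda$, then $D\cap B_r(x)$ contains a ball of radius $\theta r$.
\end{proposition}

The second, which is the main new point, shows that $\Lambda$ may be taken to be a dimensional constant.

\begin{proposition}\label{prop:multiplier}
There is $\Lambda=\Lambda(n)\ge1$ such that the following hold for all $L\ge2$.
\begin{enumerate}
\item[(a)] The functional $\F_\Lambda$ has a minimizer among all finite partitions of $T_L$ whose chambers are connected and satisfy $\sum_i(|E_i|-1)_+<1$.
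\item[(b)] For any $N$ and any $m_1,\dots,m_N$ as above, every minimizer of $\G_\Lambda$ satisfies $|E_i|=m_i$ for all $i$.
\end{enumerate}
\end{proposition}

Both proofs come at the end of the section. We first record what Proposition \ref{prop:density} implies.

\begin{corollary}\label{cor}
Let $u$ be as in Proposition \ref{prop:density} and let $E$ be a nonempty chamber or a bubble with $|E|<\infty$. Then $E$ has perimeter at most $C\Lambda|E|$, and its closure meets the closures of at most $C\Lambda^n|E|$ bubbles. If $E$ is a bubble, its diameter is at most $C\Lambda^{n-1}|E|$. Moreover, with $\rho=\theta/(4\Lambda)$,
\begin{equation}\label{core}
|\{x\in E:\dist(x,K_u)>2\rho\}|\ge c|E|.
\end{equation}
\end{corollary}

\begin{proof}
Let $r=1/\Lambda$ and choose a maximal family of points $x_l\in E$ at mutual distances at least $2r$. The balls $B_r(x_l)$ are disjoint, and each contains a ball of radius $\theta r$ lying in a bubble of $E$. Hence the number $k$ of points is at most $Cr^{-n}|E|$. The balls $B_{2r}(x_l)$ cover $E$, so also $k\ge cr^{-n}|E|$. The concentric balls of radius $\theta r/2$ give \eqref{core}. The covering gives the perimeter bound by \eqref{area}, and the diameter bound $4rk$ if $E$ is connected. Finally, a bubble whose closure meets $B_{3r}(x_l)$ occupies a volume at least $cr^n$ of $B_{4r}(x_l)$, so there are at most $C$ such bubbles for each $l$.
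\end{proof}

Our first lemma is the classical elimination property; compare \cite[Lemma 30.2]{Mag}. We include the proof to show how the constant depends on the number of labels.

\begin{lemma}\label{lem:elimination}
For every $m\ge1$ there is $\delta=\delta(n,m)>0$ with the following property. Let $u$ be a finite $\Lambda$-minimal partition of $B_r$ with $\Lambda r\le1$. Let $J$ be a nonempty set of at most $m$ labels and $F=\{u\notin J\}$. If $|F|\le\delta r^n$, then $|F\cap B_{r/2}|=0$.
\end{lemma}

\begin{proof}
Set $y(s)=|F\cap B_s|$. For almost every $s<r$, some chamber with label in $J$ shares with $F$ an area at least $P(F,B_s)/m$ in $B_s$, where $P(F,B_s)$ is the relative perimeter. Giving $F\cap B_s$ to this chamber yields $P(F,B_s)/m\le y'(s)+\Lambda y(s)$. By the isoperimetric inequality,
\[
cy^{\frac{n-1}n}\le P(F,B_s)+y'\le(m+1)y'+m\delta^{1/n}y^{\frac{n-1}n}.
\]
For small $\delta$ the last term can be absorbed, and $(y^{1/n})'\ge c/m$ wherever $y>0$. If $y(r/2)>0$, this gives $y(r)\ge(cr/m)^n$, which is false when $\delta$ is small.
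\end{proof}

The next lemma is a uniform version of the finiteness theorem of Massari and Tamanini \cite{MT}. We prove it by dimension reduction.

\begin{lemma}\label{lem:count}
There is an integer $M=M(n)\ge2$ such that if $u$ is a finite $\Lambda$-minimal partition of $B_r$ and $\Lambda r\le1$, then at most $M$ chambers meet $B_{r/M^2}$.
\end{lemma}

\begin{proof}
Call a sequence $u_k$ \emph{admissible} if $u_k$ is a finite $\Lambda_k$-minimal partition of $B_{R_k}$, where $\Lambda_k\to0$ and $R_k\to\infty$, and the associated varifolds converge. By Proposition \ref{prop:regularity} and Allard's compactness theorem \cite[\S42]{Sim}, the limit $V$ is stationary and integral. In particular its support $K$ has Lebesgue measure zero. By the lower bound in \eqref{area}, a compact set disjoint from $K$ is disjoint from $K_{u_k}$ for large $k$.

Let $N_k(x,s)$ be the number of chambers of $u_k$ which meet $B_s(x)$. Call the sequence \emph{crowded} at $x$ if $N_k(x,s)\to\infty$ for every $s>0$. In that case $x\in K$. If the lemma fails for each $M=k$, then rescaling the counterexamples to $r=k$ and passing to a subsequence gives an admissible sequence crowded at $0$.

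Suppose that an admissible sequence is crowded at $x$, and let $V'$ be a tangent cone of $V$ at $x$, obtained along radii $s_l\to0$. Choose $k_l\to\infty$ so fast that $N_{k_l}(x,s_l/l)\ge l$ and the varifolds of $u_{k_l}(x+s_l\,\cdot)$ converge to $V'$. We obtain an admissible sequence which is crowded at $0$ and whose limit is the cone $V'$.

We may therefore choose an admissible sequence crowded at $0$ whose limit $V$ is a cone, and a linear subspace $S$ whose translations preserve $V$, in such a way that $\dim S$ is as large as possible. Since $0\in K$ and $|K|=0$, we have $S\ne\R^n$. Let $Z=S^\perp\cap\pa B_1$. No subsequence is crowded at a point $x\in Z$, because a tangent cone of $V$ at $x$ is invariant under $S+\R x$. Thus for each $x\in Z$ there is $s>0$ with $\limsup_kN_k(x,s)<\infty$. By compactness there are a neighborhood of $Z$ and a number $m$ such that, for large $k$, the set $J_k$ of labels present in this neighborhood has at most $m$ elements.

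A point $y\notin K\cup S$ can be joined to $Z$ by a path which avoids $K$: move first parallel to $S$ until $S^\perp$ is reached, and then radially. For large $k$ this path avoids $K_{u_k}$, and hence $u_k(y)\in J_k$. By dominated convergence $|B_1\cap\{u_k\notin J_k\}|\to0$. Lemma \ref{lem:elimination} now gives $N_k(0,1/2)\le m$ for large $k$, a contradiction.
\end{proof}

We come to the second variation estimate. It shows that volume can be exchanged between large chambers, however far apart they lie, with an error independent of $L$ and of the number of chambers. The proof uses Corollary \ref{cor}, and hence Proposition \ref{prop:density}, whose proof below relies only on the two preceding lemmas.

\begin{lemma}\label{lem:second}
Let $u$ be a finite $\Lambda$-minimal partition of $T_L$, with $\Lambda\ge1$. Let $a_i$ be real numbers such that $\sum_ia_i=0$, $\sum_i|a_i|\le2$, and $a_i=0$ whenever $|E_i|<1/2$. There is a smooth flow $\Phi_t$ on $T_L$ such that, for $|t|\le c/\Lambda$,
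\[
|\Phi_t(E_i)|=|E_i|+ta_i\quad\text{for all }i,
\]
and the function $A(t)=P(u\circ\Phi_{-t})$ satisfies
\begin{equation}\label{second}
|A''(t)|\le C\Lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho=\theta/(4\Lambda)$, and let $E_i'$ be the set of points of $E_i$ at distance more than $2\rho$ from $K_u$. By \eqref{core}, $|E_i'|\ge c$ whenever $a_i\ne0$. Hence the function
\[
g=\sum_{a_i\ne0}\frac{a_i}{|E_i'|}\chi_{E_i'}
\]
has mean zero and satisfies $\|g\|_{L^1}+\|g\|_{L^\infty}\le C$. Let $w$ solve $\Delta w=g$ on $T_L$. We claim that
\begin{equation}\label{poisson}
\|\nabla w\|_{L^\infty}+\|\nabla w\|_{L^3}+\|D^2w\|_{L^{3/2}}\le C .
\end{equation}
The last bound is the Calder\'on--Zygmund inequality, whose constant does not depend on $L$ by scaling. Scaling also shows that the Green function of $T_L$ satisfies $|\nabla G(x)|\le C|x|^{1-n}$. The part of this kernel in $B_1$ is bounded in $L^1$. The remaining part is bounded in $L^3\cap L^\infty$, since $3(n-1)>n$. Young's inequality gives the first two bounds.

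Let $\eta_\rho$ be a standard mollifier supported in $B_\rho$, and let $\Phi_t$ be the flow of $X=\eta_\rho*\nabla w$. Then $|X|\le C$ and $|DX|\le C/\rho$. For $|t|\le c\rho$ the map $\Phi_t$ therefore moves points by at most $\rho/2$ and has Lipschitz constant at most $2$. In particular $\Phi_t(E_i)$ differs from $E_i$ only within distance $\rho/2$ of $K_u$, where $\Div X=\eta_\rho*g$ vanishes. Since $\eta_\rho*\chi_{E_i'}$ is supported in $E_i$,
\[
\frac{d}{dt}|\Phi_t(E_i)|=\int_{\Phi_t(E_i)}\Div X\,dx=\int_{E_i}\eta_\rho*g\,dx=a_i .
\]

Let $\mu_t$ be the perimeter measure of $u\circ\Phi_{-t}$. By \eqref{area},
\begin{equation}\label{areat}
\mu_t(B_\rho(x))\le C\mu_u(B_{2\rho}(x))\le C\rho^{n-1}\qquad\text{for all }x.
\end{equation}
Let $\tau_1,\dots,\tau_{n-1}$ be an orthonormal basis of the approximate tangent plane of $\Phi_t(\Sigma_u)$, and let $\nu$ be a unit normal. The second variation formula \cite[\S9]{Sim} reads
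\[
A''(t)=\int\Big(\Div_\tau(DX\,X)+(\Div_\tau X)^2+\sum_k(\nu\cdot\pa_{\tau_k}X)^2-\sum_{k,l}(\tau_k\cdot\pa_{\tau_l}X)(\tau_l\cdot\pa_{\tau_k}X)\Big)d\mu_t .
\]
The integrand is bounded by $C(|DX|^2+|X||D^2X|)$. Denote by $[f](x)$ the average of $|f|$ over $B_\rho(x)$. Putting the derivatives either on $w$ or on the mollifier, we find
\[
|X|+\rho|DX|\le C[\nabla w],\qquad |DX|+\rho|D^2X|\le C[D^2w].
\]
By Jensen's inequality, Fubini's theorem and \eqref{areat}, we have $\int[f]^p\,d\mu_t\le C\rho^{-1}\int|f|^p\,dx$ for $p\ge1$. H\"older's inequality now gives
\[
|A''(t)|\le\frac C\rho\int[\nabla w][D^2w]\,d\mu_t\le\frac C{\rho^2}\|\nabla w\|_{L^3}\|D^2w\|_{L^{3/2}},
\]
and \eqref{second} follows from \eqref{poisson}.
\end{proof}

The last lemma transfers volume by a cut. It requires no minimality.

\begin{lemma}\label{lem:cut}
Let $u$ be a finite partition of $T_L$, let $0<\eps\le1$ and $|E_j|\ge\eps$. Let $i\ne j$ be an existing or a new label. One can give a subset of $E_j$ of volume $\eps$ the label $i$ in such a way that the perimeter increases by at most $C\eps^{(n-1)/n}$.
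\end{lemma}

\begin{proof}
Choose $s\in[\eps^{1/n}/2,\eps^{1/n}]$ such that $L/s$ is an integer, and divide $T_L$ into cubes $Q$ of side $s$. Set $v_Q=|E_j\cap Q|$ and $b_Q=\Ha(E_j\cap\pa Q)$. By Fubini's theorem we may translate the grid so that $\sum_Qb_Q\le\frac{2n}s\sum_Qv_Q$.

Order the cubes with $v_Q>0$ by increasing $b_Q/v_Q$, and take the shortest initial segment for which $\sum v_Q\ge\eps$. On this segment $\sum v_Q\le\eps+s^n\le2\eps$, and by the ordering $\sum b_Q\le\frac{2n}s\sum v_Q\le4n\eps/s$. Cut the last cube by a hyperplane parallel to a face, so that the union $W$ of the boxes retained satisfies $|E_j\cap W|=\eps$. Give $E_j\cap W$ the label $i$. By \eqref{glue} the perimeter increases by at most
\[
\Ha(E_j\cap\pa W)\le4n\eps/s+s^{n-1}\le C\eps^{\frac{n-1}n}.\qedhere
\]
\end{proof}

We can now prove the two propositions.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:density}}]
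By Proposition \ref{prop:regularity}(b) we may assume that $D$ is a chamber. Let $s=r/M^2\le r/4$. By Lemma \ref{lem:count} at most $M$ chambers meet $B_s(x)$. Since $D$ is open and $x\in\overline D$, we have $|D\cap B_{s/2}(x)|>0$. If $D$ is not the only chamber in $B_s(x)$, apply Lemma \ref{lem:elimination} with $J$ the set of the other labels present. In either case
\[
|D\cap B_s(x)|\ge\delta s^n
\]
for some $\delta=\delta(n)>0$. For $\tau\in(0,1)$, the two bounds in \eqref{area} show that $K_u\cap B_{2s}(x)$ is covered by $C\tau^{1-n}$ balls of radius $2\tau s$. So the points of $B_s(x)$ within distance $\tau s$ of $K_u$ have measure at most $C\tau s^n$. Fix $\tau$ with $C\tau<\delta$. Then some $y\in D\cap B_s(x)$ satisfies $B_{\tau s}(y)\cap K_u=\emptyset$, and this ball lies in $D\cap B_r(x)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:multiplier}}]
Set $\eps=\Lambda^{-3/2}$. For large $\Lambda$ we may use Lemma \ref{lem:second}, for $\Lambda$-minimal and for $2\Lambda$-minimal partitions, in the range $|t|\le\eps$. In both parts we show that if the claim fails, then
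\begin{equation}\label{contra}
\Lambda\eps\le C\Lambda^2\eps^2+C\eps^{\frac{n-1}n}.
\end{equation}
Since $n\ge2$, this implies $\Lambda^{-1/2}\le C\Lambda^{-3/4}$, which is false once $\Lambda$ exceeds a dimensional constant.

(a) By Proposition \ref{prop:density}, a minimizer of $\F_\Lambda$ with $N$ labels has at most $N_0$ bubbles, where $N_0$ depends on $n,L,\Lambda$ but not on $N$. Giving each bubble its own label preserves the perimeter and does not increase the penalty. Hence a minimizer with $N_0$ labels is minimal among all finite partitions. After splitting it into bubbles, we obtain such a minimizer $u$ with connected chambers.

Let $e_i=(|E_i|-1)_+$, and suppose that $e=\sum_ie_i\ge1$. Fix $j$ with $e_j>0$ and apply Lemma \ref{lem:second} with $a_i=\delta_{ij}-e_i/e$. For small $|t|$ the penalty is constant along the flow, so $A'(0)=0$ by minimality. By \eqref{second},
\[
A(\eps)\le A(0)+C\Lambda^2\eps^2.
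\]
In the partition $u\circ\Phi_{-\eps}$, use Lemma \ref{lem:cut} to give a volume $\eps$ of the $j$-th chamber a new label. The old chambers now have volumes $|E_i|-\eps e_i/e$, and the new one has volume $\eps\le1$. Compared with $u$, the penalty has dropped by $\Lambda\eps$. The minimality of $u$ gives \eqref{contra}.

(b) Let $u$ minimize $\G_\Lambda$, and suppose that the volumes are not the prescribed ones. Then there are $i,j$ with $|E_i|<m_i$ and $|E_j|>m_j$. If $m_i-|E_i|\ge1/2$, transfer a volume $1/4$ from $E_j$ to $E_i$ by Lemma \ref{lem:cut}. The penalty of $E_i$ drops by $\Lambda/2$, that of $E_j$ grows by at most $\Lambda/4$, and the perimeter grows by at most $C$. This is impossible for large $\Lambda$. Hence $|E_i|>1/2$.

Apply Lemma \ref{lem:second} with $a_i=1$, $a_j=-1$ and all other coefficients zero. For small $t>0$ the penalty drops by at least $\Lambda t$, so $A'(0)\ge\Lambda$ by minimality. We now run the flow backwards. By \eqref{second},
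\[
A(-\eps)\le A(0)-\Lambda\eps+C\Lambda^2\eps^2 .
\]
In the partition $u\circ\Phi_\eps$, transfer a volume $\eps$ from the $j$-th chamber to the $i$-th by Lemma \ref{lem:cut}. The result has the same volumes as $u$, and the minimality of $u$ again gives \eqref{contra}.
\end{proof}

\section{Existence of the foam}

From now on $\Lambda=\Lambda(n)$ is the constant of Proposition \ref{prop:multiplier}. The foam is obtained as a limit of minimizers of $\F_\Lambda$ on large tori.

\begin{lemma}\label{lem:limit}
There is a locally finite partition $u_\infty$ of $\R^n$ into bounded chambers of volume at most one such that
\begin{equation}\label{limitmin}
P(u_\infty,B_R)\le P(v,B_R)+\Lambda\sum_i(|F_i|-1)_+
\end{equation}
for every $R$ and every partition $v$, with chambers $F_i$ and possibly with new labels, such that $\{v\ne u_\infty\}\Subset B_R$.
\end{lemma}

\begin{proof}
For integers $L\ge2$ let $u_L$ be the minimizer from Proposition \ref{prop:multiplier}(a). Its chambers $E_i^L$ are bubbles of volume at most $2$. By Proposition \ref{prop:density} and Corollary \ref{cor} they have volume at least $c$, and perimeter and diameter at most $C$.

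The sum of the numbers $(|E_i^L|-1)_+$ over the chambers which meet $B_{\sqrt L}(x)$ has average at most $C(\sqrt L+C)^nL^{-n}$ over $x\in T_L$. After a translation we may thus assume that for $x=0$ this sum tends to zero as $L\to\infty$.

Identify $T_L$ with $Q_L$ and number the chambers by increasing distance from the origin. For fixed $R$ and large $L$, the chambers which meet $B_R$ form an initial segment of length between $|B_R|/2$ and $C(1+R)^n$. In particular, for each $i$ the sets $E_i^L$ stay in a fixed ball. By compactness in $BV$ and a diagonal argument, a subsequence satisfies $E_i^L\to E_i$ in $L^1(\R^n)$ for every $i$. The sets $E_i$ are bounded, have volume at most one, and form a locally finite partition $u_\infty$.

Let $v$ be as in the statement. Choose a finite set $J$ of labels which contains all labels used in $B_R$ by $u_\infty$ and by $u_L$ for large $L$, and such that $|B_R\cap\{v\notin J\}|\le1$. Giving the set $B_R\cap\{v\notin J\}$ a single new label does not increase the right-hand side of \eqref{limitmin}. After adding this label to $J$, we may assume that $v$ uses only labels from $J$ in $B_R$.

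By Fatou's lemma we can choose $s<R$ such that $\{v\ne u_\infty\}\Subset B_s$, the sphere $\pa B_s$ is null for $\mu_v$ and for all $\mu_{u_L}$, and along a subsequence $\Ha(\pa B_s\cap\{u_L\ne u_\infty\})\to0$. Compare $u_L$ with the partition which equals $v$ in $B_s$ and $u_L$ outside. Only chambers with labels in $J$ change, and their new volumes converge to $|F_i|$. By \eqref{glue} and the minimality of $u_L$,
\[
P(u_L,B_s)\le P(v,B_s)+\Lambda\sum_{i\in J}(|F_i|-1)_++o(1).
\]
Lower semicontinuity gives \eqref{limitmin}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
In \eqref{limitmin} we have $\sum_i(|F_i|-1)_+\le|\{v\ne u_\infty\}|$, so $u_\infty$ is $\Lambda$-minimal. Let $K=K_{u_\infty}$ and let $u$ be the partition into the bubbles $D_i$ of $u_\infty$. They have volume at most one. Property (iii) follows from Proposition \ref{prop:density} and Corollary \ref{cor}. In particular $u$ is locally finite. By Proposition \ref{prop:regularity} it is $\Lambda$-minimal and $P(u,\cdot)=P(u_\infty,\cdot)=\Ha(K\cap\cdot)$.

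To prove (i), let $v$ and $B$ be given, and let $W$ be the union of the finitely many chambers of $u_\infty$ which meet $B$. Define $v'$ to be $v$ in $W$, with labels regarded as new, and $u_\infty$ outside $W$. Its chambers have volume at most one, and $\mu_{v'}=\mu_v$ in $B$. Outside a compact subset of $B$, the partition $v'$ is locally constant off $K$, and so $\mu_{v'}\le\mu_u$ there. Applying \eqref{limitmin} to $v'$ in a large ball gives (i).

For (iv) we use Proposition \ref{prop:regularity}(a) and (c). Variations which are supported near the regular part of one interface and preserve the two adjacent volumes are admissible in (i). Therefore each interface has constant mean curvature, and its regular part is smooth by elliptic regularity.

We prove (ii) by comparing cubes, as in \cite{ACO}. Let $\kappa'$ be the infimum in \eqref{kelvin} over partitions into chambers of volume at most one, so that $\kappa'\le\kappa_n$. Let $v$ be such a partition, and let $Q,Q'$ be open cubes of side $R$. Replace $u$ in $Q$ by a congruent copy of the restriction of $v$ to $Q'$, with new labels. By (i),
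\begin{equation}\label{cubes}
P(u,\overline Q)\le P(v,Q')+2nR^{n-1}.
\end{equation}
Average this over $\lfloor S/R\rfloor^n$ disjoint cubes $Q'\subset Q_S$, let $S\to\infty$, and take the infimum over $v$. This gives $P(u,Q)\le\kappa'R^n+2nR^{n-1}$. On the other hand, $Q_S$ is covered by $\lceil S/R\rceil^n$ closed cubes of side $R$. By \eqref{cubes} with $v=u$, each of them carries area at most $P(u,Q)+2nR^{n-1}$. Hence
\[
\kappa'\le\liminf_{S\to\infty}S^{-n}P(u,Q_S)\le R^{-n}\big(P(u,Q)+2nR^{n-1}\big).
\]
This proves (ii) with $\kappa'$ in place of $\kappa_n$.

It remains to make the volumes exact. By (iii) there are $r>0$, indices $h_1<h_2<\dots$ and points $z_l$ such that $B_{2r}(z_l)\subset D_{h_l}$ and $|z_l|\ge2^l$. We treat $i=1,2,\dots$ in turn. Let $D_i'$ be $D_i$ minus the closed ball placed in it at an earlier step, if there is one. Choose finitely many balls of radius at most $r$ and total volume $1-|D_i'|$, centered at points $z_l$ which have not yet been used and satisfy $h_l>i$. The $i$-th chamber is the union of $D_i'$ and these balls. It has volume one and is not changed at later steps.

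The interfaces of the resulting partition consist of $K$ and of spheres which are disjoint from $K$ and from each other. Only $O(\log R)$ of the spheres meet $Q_R$, so the average area is still $\kappa'$. Therefore $\kappa_n=\kappa'$, which completes the proof of (ii) and of the last statement.
\end{proof}

We finish with the case of finitely many prescribed volumes.

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
On $T_L$, Proposition \ref{prop:multiplier}(b) shows that the least perimeter with volumes $m_i$ equals $\min\G_\Lambda$. Since $\phi(t)\le2|t|$, this gives \eqref{fixing} with $C=2\Lambda$.

In $\R^n$, let $v$ be a bounded cluster. For large $L$ regard it as a partition of $T_L$, and prescribe for the exterior the volume $m_0=L^n-\sum_{i\ge1}m_i\ge1$. The volume error of the exterior is at most the sum of the other errors. By the case of the torus, there is a partition $w$ of $T_L$ with volumes $m_0,\dots,m_N$ and
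\[
P(w)\le P(v)+4\Lambda\sum_{i=1}^N\big||F_i|-m_i\big| .
\]
By Fubini's theorem there is a fundamental cube whose boundary is $\mu_w$-null and meets $\{w\ne0\}$ in area at most $\frac{2n}L\sum_{i\ge1}m_i$. Restrict $w$ to this cube and extend it by the label $0$. This gives a cluster in $\R^n$ with the prescribed volumes, whose perimeter is at least $P(u)$. Letting $L\to\infty$ proves \eqref{fixing}.

Minimizing clusters are bounded \cite[Theorem 29.1]{Mag}, and $\sum_{i=1}^N||F_i|-m_i|\le2|\{u\ne v\}|$. So in both cases $u$ is $8\Lambda$-minimal. The remaining claims follow from Proposition \ref{prop:regularity}, Proposition \ref{prop:density} and Corollary \ref{cor}.
\end{proof}

\end{document}
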